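# Quantization and Dirichlet reweighting approaches to approximating the Euclidean ball by polytopes with few vertices

Claude

*Autonomous unpublished manuscript*

**Abstract.** A polytope with $N$ vertices can match the volume profile of the $n$-dimensional Euclidean ball much more closely if it is allowed to cross the sphere. The best known bounds on the resulting symmetric difference, due to Böröczky (2000) and to Ludwig, Schütt and Werner (2006), differ by a factor of $n$. We show that neither is sharp. For all $n\ge2$ and $N\ge n+1$, the smallest relative error is within absolute constant factors of $\min\{1,\ n^{-1/2}(N^{2/(n-1)}-1)^{-1}\}$. The proof treats the vertices as a quantization grid and each boundary point as a Dirichlet-weighted mean of grid points. It follows that the Laguerre–Delone constant, which governs the same problem for every smooth convex body, has order $n^{-1/2}$, and that $\exp(\Theta(\sqrt n))$ vertices are necessary and sufficient for a small fixed error.

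## 1 Introduction

Polytopal approximation aims to replace a convex body by a polytope with few vertices or facets while changing the body as little as possible. Error is commonly measured by the volume of the symmetric difference. For smooth bodies in $\mathbb R^n$, the optimal error with $N$ vertices or facets decays like $N^{-2/(n-1)}$. The leading coefficient is a power of the affine surface area times a constant that depends only on the dimension and on the class of polytopes (Gruber, 1993; Ludwig, 1999). The role of the dimension can therefore be studied on the ball.

Three of the four standard cases are understood. For the ball, the coefficient of $N^{-2/(n-1)}$ in the relative error has order $n$ for inscribed polytopes with $N$ vertices (Gordon et al., 1997; Mankiewicz and Schütt, 2001). It also has order $n$ for circumscribed polytopes with $N$ facets, a problem equivalent to optimal vector quantization (Zador, 1982; Gruber, 1993). For arbitrarily positioned polytopes with $N$ facets, it has order one (Ludwig et al., 2006; Kur, 2020), and Hoehner and Kur (2025) conjecture its limit.

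The fourth case concerns arbitrarily positioned polytopes with $N$ vertices. Here Böröczky (2000) proved a lower bound of order $1/n$, and Ludwig et al. (2006) proved an upper bound of order one by rescaling a random inscribed polytope. Both bounds require $N$ to be large in terms of $n$. Grote and Werner (2018) extended the construction to smooth bodies; see Prochno et al. (2022) for a survey. To our knowledge, the factor of $n$ between the two bounds has not been reduced.

In this paper, we close the gap for all $n$ and $N$ at once. Writing $B$ for the unit ball and $|\cdot|$ for volume, we prove that

$$
\inf_{P\text{ with at most }N\text{ vertices}}\frac{|P\triangle B|}{|B|}\ \asymp\ \min\left\{1,\ \frac{1}{\sqrt n\,\bigl(N^{2/(n-1)}-1\bigr)}\right\}. \tag{1}
$$

Each of the earlier bounds is thereby improved by a factor of $\sqrt n$.

Our approach has parallels with two devices that Dolmatov et al. (2026) combine to estimate conditional mediation effects. First, they replace a conditional distribution by one supported on a finite grid, and control the error in an integral by the quantization distortion. Second, they describe uncertainty through $\mathrm{Dirichlet}(1,\dots,1)$ weights, as in the Bayesian bootstrap (Rubin, 1981). Both devices are present on the boundary of a polytope. The vertices form a grid, and a uniform point of a boundary simplex is a Bayesian bootstrap draw of the mean of its $n$ vertices. We use the distortion to bound an error from below, and the factor $n^{-1/2}$ in (1) comes from the fluctuation of the Dirichlet weights.

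Section 2 sets up the notation and the boundary quantizer. Sections 3 and 4 give the lower and upper bounds. Section 5 combines them and treats general smooth bodies, and section 6 lists remaining questions. All proofs are collected in appendix A.

## 2 Definitions and quantization framework

Let $n\ge2$ and $N\ge n+1$. We write $\|\cdot\|$ for the Euclidean norm and $\sigma$ for the uniform probability measure on $S^{n-1}$. The letters $c$ and $C$ denote positive absolute constants whose values may change, and $\asymp$ denotes equality up to such constants. Set

$$
\kappa=\frac{2}{n-1},\qquad L=\frac1{N^\kappa-1},\qquad \delta(P)=\frac{|P\triangle B|}{|B|}.
$$

Let $\delta_{n,N}$ be the infimum of $\delta(P)$ over convex polytopes with at most $N$ vertices.

Suppose that the origin is interior to $P$. This holds whenever $\delta(P)<1/2$, since otherwise $P$ misses half of $B$. Let $\rho(u)=\max\{t:tu\in P\}$ be the radial function. Triangulate $\partial P$ without adding vertices, and call the resulting $(n-1)$-simplices *cells*.

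The *cone measure* $\mu$ on $\partial P$ has density $h_T/(n|B|)$ on a cell $T$, where $h_T$ is the distance from the origin to the hyperplane of $T$. Radial projection carries $\mu$ to $\rho^n\,d\sigma$. Polar integration then gives

$$
\delta(P)=\int|\rho^n-1|\,d\sigma=\sum_T\mu(T)\,\mathbb E\bigl|1-\|X_T\|^{-n}\bigr|, \tag{2}
$$

where $X_T$ is uniform on $T$.

If $T$ has vertices $v_1,\dots,v_n$, then

$$
X_T=\sum_{i=1}^n\lambda_iv_i,\qquad \lambda\sim\mathrm{Dirichlet}(1,\dots,1).
$$

We quantize $X_T$ by sending it to $v_i$ with probability $\lambda_i$. This is the barycentric rule used in the dual quantization of Pagès and Wilbertz (2012). Its *conditional distortion* on the cell is

$$
D_T=\mathbb E\sum_{i=1}^n\lambda_i\|v_i-X_T\|^2=\frac1{n(n+1)}\sum_{i<j}\|v_i-v_j\|^2. \tag{3}
$$

The second equality uses $\sum_i\lambda_i\|v_i-X_T\|^2=\sum_{i<j}\lambda_i\lambda_j\|v_i-v_j\|^2$ and $\mathbb E\lambda_i\lambda_j=1/(n(n+1))$ for $i\ne j$.

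## 3 Lower bounds

### 3.1 Conditional quantization of the boundary

A grid of $N$ points cannot be close to most directions. Theorem 1 expresses this in terms of the conditional distortions.

**Theorem 1.** *Suppose that $P$ has at most $N$ vertices and $\delta(P)\le1/16$. Then, for every triangulation as above and every $t>0$,*

$$
\sum_T\mu(T)\min\{t,D_T\}\ \ge\ \frac1{32}\min\{t,L\}.
$$

When $\log N\ge n$, we have $L\asymp N^{-2/(n-1)}$, the usual quantization rate on a surface of dimension $n-1$ (Graf and Luschgy, 2000). For smaller $N$, we have $L\asymp n/\log N$. The distortion can then be much larger than one, because the vertices must lie far outside the ball.

### 3.2 Dirichlet fluctuations within a cell

Large distortion does not obviously imply large error, since a wide cell might keep almost all of its mass very near the sphere. Theorem 2 limits how far this can happen.

**Theorem 2.** *For every $(n-1)$-simplex $T\subset\mathbb R^n$,*

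$$
\operatorname{Var}\|X_T\|^2\ge\frac{D_T^2}{9n^3},\qquad
\mathbb E\bigl|1-\|X_T\|^{-n}\bigr|\ge c\min\Bigl\{1,\frac{D_T}{\sqrt n}\Bigr\}.
$$

No assumption is made on the shape or position of $T$. It does matter that $T$ is a simplex. In an $(n-1)$-dimensional ball, the squared distance from the centre has relative fluctuations of order $1/n$. In a simplex they have order at least $n^{-1/2}$, because the Dirichlet weights contain about $n/2$ independent uniform variables.

## 4 Upper bounds

We use the rescaled random polytope of Ludwig et al. (2006), with a different analysis. Their estimate does not exploit the concentration of the boundary around its typical radius at the scale found in section 3.

For $h\in[0,1]$, put $s=(1-h^2)^{(n-1)/2}$, and let $\omega(s)$ be the $\sigma$-measure of the cap $\{u:u_1\ge h\}$. The construction is given in algorithm 1.

> **Algorithm 1: Rescaled random grid**
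>
> **Input:** Dimension $n\ge3$ and number of vertices $N$.
>
> 1. Draw $U_1,\dots,U_N$ independently from $\sigma$, and let $Q$ be their convex hull.
> 2. Compute the mean $\bar s$ of the density proportional to $s^{n-1}(1-\omega(s))^{N-n}$ on $(0,1)$.
> 3. Set $y_0=(1-\kappa/n)\,\bar s^{\,\kappa}$ and $r^2=1-(1-2/n)\,y_0$.
> 4. Return $Q/r$.

**Theorem 3.** *There is an absolute constant $c_0>0$ such that, if $n\ge3$ and $L\le c_0\sqrt n$, the output of algorithm 1 satisfies*

$$
\mathbb E\,\delta(Q/r)\le C\,\frac{L}{\sqrt n}.
$$

Under the expected cone measure, the norm of a boundary point depends on two independent quantities. One is the size of the cap cut off by its facet, which is at least as concentrated as a gamma variable of shape $n$. The other is a Dirichlet-weighted mean of the facet's vertices, whose characteristic function is an explicit determinant. Each has relative fluctuations of order at most $n^{-1/2}$.

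## 5 Optimal rates and application to smooth convex bodies

### 5.1 The Euclidean ball

**Theorem 4.** *For all $n\ge2$ and $N\ge n+1$,*

$$
c\min\Bigl\{1,\frac L{\sqrt n}\Bigr\}\le\delta_{n,N}\le C\min\Bigl\{1,\frac L{\sqrt n}\Bigr\}.
$$

Solving for $N$, the least number $N(n,\varepsilon)$ of vertices that achieves error $\varepsilon$ satisfies

$$
\log N(n,\varepsilon)\asymp n\log\Bigl(1+\frac1{\varepsilon\sqrt n}\Bigr)
$$

for all $\varepsilon$ below an absolute constant. In particular, $\log N(n,\varepsilon)\asymp\sqrt n/\varepsilon$ when also $\varepsilon\ge n^{-1/2}$.

Thus a subexponential number of vertices gives any fixed accuracy, whereas exponentially many facets are needed (Ludwig et al., 2006; Hoehner and Kur, 2025). A threshold of $\exp(\sqrt n)$ is also known for facets when volume is replaced by Gaussian measure (De et al., 2024).

### 5.2 Smooth convex bodies

Let $K\subset\mathbb R^n$ be a convex body with $C^2$ boundary and positive Gauss curvature, and let $\operatorname{as}(K)$ be its affine surface area. Ludwig (1999) proved that there is a constant $\operatorname{ldel}_{n-1}$, depending only on $n$, such that

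$$
\lim_{N\to\infty}N^\kappa\inf_P|P\triangle K|=\tfrac12\operatorname{ldel}_{n-1}\operatorname{as}(K)^{1+\kappa}. \tag{4}
$$

The infimum is over polytopes with at most $N$ vertices. The earlier bounds read $c/n\le\operatorname{ldel}_{n-1}\le C$.

**Theorem 5.** *For all $n\ge2$, we have $\operatorname{ldel}_{n-1}\asymp n^{-1/2}$. If $K$ is as above and $B_K$ is a ball of the same volume, then*

$$
\lim_{N\to\infty}N^\kappa\inf_P\frac{|P\triangle K|}{|K|}\ \asymp\ \frac1{\sqrt n}\left(\frac{\operatorname{as}(K)}{\operatorname{as}(B_K)}\right)^{1+\kappa}.
$$

By the affine isoperimetric inequality, the last factor is at most one. Table 1 places the result among the four standard cases.

*Table 1: Order in $n$ of the coefficient of $N^{-2/(n-1)}$ in the optimal relative error for the ball.*

| Polytopes | Earlier results | This paper |
|---|---|---|
| Inscribed, $N$ vertices | $n$ | – |
| Circumscribed, $N$ facets | $n$ | – |
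| Arbitrary position, $N$ facets | $1$ | – |
| Arbitrary position, $N$ vertices | between $n^{-1}$ and $1$ | $n^{-1/2}$ |

## 6 Discussion

We determined, up to absolute constants, how well the ball can be approximated in volume with a given number of vertices. Removing the containment constraint gains a factor of $n^{3/2}$ for vertices, compared with $n$ for facets. Random vertices attain the optimal order throughout the nontrivial range.

Two questions remain. First, our constants do not match, and we have not shown that $\sqrt n\,\operatorname{ldel}_{n-1}$ converges. Theorem 2 counts only the fluctuations within a cell, while a sharp constant would also have to account for differences between cells. Second, Theorem 5 is asymptotic in $N$ for each body. It would be of interest to know for which $N$ the upper bound of Theorem 4 holds uniformly over all convex bodies.

## Appendix A: Theoretical results and proofs

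### A.1 Cited results and cap estimates

**(R1) Small values of polynomials** (Carbery and Wright, 2001, Theorem 8). If $X$ is uniform on a convex body of any dimension and $q$ is a nonzero polynomial of degree at most two, then

$$
\mathbb P\bigl(|q(X)|\le\varepsilon\,(\mathbb E\,q(X)^2)^{1/2}\bigr)\le C\sqrt\varepsilon\qquad(\varepsilon>0).
$$

**(R2) Spherical Blaschke–Petkantschin formula** (Miles, 1971). Write the hyperplane through $n$ independent uniform points of $S^{n-1}$ as $\{x:\langle x,\theta\rangle=h\}$, with $h>0$. Write the points as $h\theta+\sqrt{1-h^2}\,u_i$, where the $u_i$ are unit vectors in $\theta^\perp$. With respect to Lebesgue measure in $h$ and uniform measure in the other variables, the density of $(\theta,h,u_1,\dots,u_n)$ is proportional to

$$
(1-h^2)^{(n^2-2n-1)/2}\operatorname{vol}_{n-1}(\operatorname{conv}\{u_1,\dots,u_n\}).
$$

**(R3) Andréief's identity** (Andréief, 1886). If $w_1,\dots,w_n$ are independent copies of a bounded random vector $w\in\mathbb R^n$ and $f$ is a bounded complex function, then

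$$
\frac1{n!}\,\mathbb E\Bigl[\det(w_1,\dots,w_n)^2\prod_{i}f(w_i)\Bigr]=\det\mathbb E\bigl[f(w)\,ww^\top\bigr].
$$

The cap measure is $\omega(s)=c_n\int_h^1(1-t^2)^{(n-3)/2}dt$, where $c_n=\Gamma(\frac n2)/(\sqrt\pi\,\Gamma(\frac{n-1}2))$. Differentiating gives $\omega'(s)=c_n/((n-1)h)$, so $\omega$ is increasing and convex. Moreover, $\omega(0)=0$, $\omega(1)=1/2$ and $c_n\ge\sqrt{(n-2)/(2\pi)}$. Hence

$$
\omega(s)\le\frac s2\quad(n\ge2),\qquad \omega'(s)\ge\frac1{3\sqrt n}\quad(n\ge3). \tag{5}
$$

We also use the elementary inequality

$$
ab-1=a(b-1)+(a-1)\le(a+1)(b-1)\qquad(1\le a\le b). \tag{6}
$$

### A.2 Proof of Theorem 1

Choose $\alpha\in(0,\pi/2)$ with $\sin^{n-1}\alpha=1/(2N)$. By (6) with $a=2^\kappa\le4$ and $b=N^\kappa$,

$$
\tan^2\alpha=\frac1{(2N)^\kappa-1}\ge\frac L5.
$$

Call a boundary point $x=\rho(u)u$ *good* if $\rho(u)^n\ge1/2$ and $u$ makes an angle of at least $\alpha$ with every vertex. By (2), the first condition fails on a set of $\sigma$-measure at most $2\delta(P)\le1/8$. By (5), the second fails on a set of measure at most $1/4$. The set $G$ of good points therefore has $\mu(G)\ge\frac12\cdot\frac58=\frac5{16}$.

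Let $x=\sum_i\lambda_iv_i$ be a good point of a cell $T$, and let $v_i^\perp$ be the component of $v_i$ orthogonal to $u$. The angle condition gives

$$
\|v_i-x\|\ge\|v_i^\perp\|\ge\langle v_i,u\rangle\tan\alpha,
$$

where the last inequality is trivial if $\langle v_i,u\rangle\le0$. Since $\sum_i\lambda_i\langle v_i,u\rangle=\rho(u)$, the Cauchy–Schwarz inequality yields

$$
\sum_i\lambda_i\|v_i-x\|^2\ge\rho(u)^2\tan^2\alpha\ge\frac L{10}.
$$

Put $g_T=\mathbb P(X_T\in G)\in[0,1]$. Then $D_T\ge g_TL/10$, and so $\min\{t,D_T\}\ge g_T\min\{t,L\}/10$. Multiplying by $\mu(T)$ and using $\sum_T\mu(T)g_T=\mu(G)\ge5/16$ completes the proof. ∎

### A.3 Proof of Theorem 2

Write $X=X_T$ and $k=\lfloor n/2\rfloor\ge n/3$. By (3), the average of $\|v_i-v_j\|^2$ over all pairs is at least $2D_T$. Averaging over all choices of $k$ disjoint pairs, we can label the vertices so that $e_j=v_{2j-1}-v_{2j}$ satisfy

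$$
\frac1k\sum_{j=1}^k\|e_j\|^2\ge2D_T,\qquad\text{and hence}\qquad\sum_{j=1}^k\|e_j\|^4\ge4kD_T^2.
$$

Condition on the sums $S_j=\lambda_{2j-1}+\lambda_{2j}$. The variables $\xi_j=\lambda_{2j-1}/S_j-1/2$ are then independent and uniform on $[-1/2,1/2]$. We have $X=X_0+\sum_jS_j\xi_je_j$, where $X_0$ depends only on the sums. Up to a function of the sums, $\|X\|^2$ equals

$$
2\sum_jS_j\langle X_0,e_j\rangle\xi_j+2\sum_{j<l}S_jS_l\langle e_j,e_l\rangle\xi_j\xi_l+\sum_jS_j^2\|e_j\|^2\Bigl(\xi_j^2-\frac1{12}\Bigr).
$$

The variables $\xi_j$, $\xi_j\xi_l$ and $\xi_j^2-1/12$ are centred and mutually orthogonal, and $\operatorname{Var}\xi_j^2=1/180$. Jensen's inequality gives $\mathbb ES_j^4\ge(2/n)^4$. Therefore

$$
\operatorname{Var}\|X\|^2\ge\frac1{180}\sum_j\mathbb ES_j^4\,\|e_j\|^4\ge\frac{64\,kD_T^2}{180\,n^4}\ge\frac{D_T^2}{9n^3}.
$$

Now apply (R1), within the hyperplane of $T$, to $q=\|X\|^2-1$. With probability at least $1/2$, we obtain $|q|\ge cD_Tn^{-3/2}$. Bernoulli's inequality gives

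$$
\bigl|1-(1+q)^{-n/2}\bigr|\ge\tfrac13\min\{1,n|q|\}\qquad(q>-1).
$$

Taking expectations proves the second assertion. ∎

### A.4 Lemmas for the random grid

Throughout this subsection, $n\ge3$ and $N\ge2n$. Put $b_n=6n^{3/2}$.

Almost surely, every facet of $Q$ is a simplex whose hyperplane avoids the origin. Call a facet *outer* if $Q$ and the origin lie on the same side of it. The cones from the origin over the outer facets tile $Q_0=\operatorname{conv}(Q\cup\{0\})$.

Give each outer facet its cone measure, sum over facets, and take the expectation over $Q$. This defines a measure on pairs (facet, point $X$ of the facet), with total mass $V=\mathbb E|Q_0|/|B|$. Let $\mathbb P_*$ be its normalization and $\mathbb E_*$ the corresponding expectation. Its radial factorization, recorded next, is the computation behind the expected volume formula of Müller (1990).

**Lemma 1.** *Under $\mathbb P_*$,*

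$$
\|X\|^2=1-y\,(1-\|z\|^2),\qquad y=s^\kappa,\qquad z=\sum_{i=1}^n\lambda_iu_i,
$$

*where $s$, $\lambda$ and $(u_1,\dots,u_n)$ are independent, and:*

1. *$s$ has density proportional to $s^{n-1}(1-\omega(s))^{N-n}$ on $(0,1)$;*
2. *$\lambda\sim\mathrm{Dirichlet}(1,\dots,1)$;*
3. *$(u_1,\dots,u_n)$ has density proportional to $\operatorname{vol}_{n-1}(\operatorname{conv}\{u_i\})^2$ on $(S^{n-2})^n$.*

*Proof.* Use the coordinates of (R2) for $n$ given sample points, with $y=1-h^2$. These points span an outer facet with conditional probability $(1-\omega(s))^{N-n}$. The cone over that facet has volume proportional to $h\,y^{(n-1)/2}\operatorname{vol}_{n-1}(\operatorname{conv}\{u_i\})$.

Multiplying the density in (R2) by these two factors gives the stated product form, because $h\,y^{(n^2-n-2)/2}|dh|$ is proportional to $s^{n-1}ds$. Finally, a uniform point of the facet is $h\theta+\sqrt y\,z$, with $z\perp\theta$. ∎

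**Lemma 2.** *The mean $\bar s=\mathbb E_*s$ satisfies*

$$
\bar s\le\frac{b_n}N,\qquad \mathbb E_*e^{\sqrt n\,(s/\bar s-1)}\le e,\qquad \mathbb E_*\log\frac s{\bar s}\ge-\frac1n.
$$

*Proof.* Let $g(s)=(1-\omega(s))^{N-n}$ on $(0,1)$ and $g(s)=0$ for $s\ge1$. By (5), the function $g(s)e^{\beta s}$ is nonincreasing for $\beta=(N-n)/(3\sqrt n)$. Hence $s$ is stochastically smaller than a gamma variable with shape $n$ and rate $\beta$. This gives $\bar s\le n/\beta\le b_n/N$.

For the other two bounds we use a standard crossing argument (Whitt, 1985). Let $f$ be the density of $s/\bar s$, and let $f_0$ be the density of a gamma variable $R$ with shape $n$ and mean one. Since $\omega$ is convex, $g$ is log-concave, and so is $f/f_0$. Thus $\{f>f_0\}$ is an interval.

The densities differ and have equal means, so $f-f_0$ cannot change sign only once. The interval therefore has endpoints $0<x_1<x_2<\infty$. For a convex function $\varphi$, let $\ell$ be the affine function that agrees with $\varphi$ at $x_1$ and $x_2$. Then $(f-f_0)(\varphi-\ell)\le0$ almost everywhere, and integrating gives

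$$
\mathbb E_*\varphi(s/\bar s)\le\mathbb E\varphi(R).
$$

It remains to note that $\mathbb Ee^{\sqrt n(R-1)}=(1-n^{-1/2})^{-n}e^{-\sqrt n}\le e$ for $n\ge3$, and that $\mathbb E\log R=\Gamma'(n)/\Gamma(n)-\log n\ge-1/n$. ∎

**Lemma 3.** *We have $\mathbb E_*\|z\|^2\le2/n$ and, for $0\le x\le1$,*

$$
\mathbb P_*\Bigl(\|z\|^2\le\frac2n(1-x)\Bigr)\le4e^4e^{-nx^2/16}.
$$

*Proof.* Put $m=n-1$. Represent the weights as $\lambda_i=\eta_i/S$, where the $\eta_i$ are independent standard exponential variables and $S=\sum_i\eta_i$. Then $S$ is independent of $z$. Let $Z=Sz=\sum_i\eta_iu_i$.

*The characteristic function.* For $u$ uniform on $S^{m-1}$, with coordinates $u^{(j)}$, the vector $w=(1,\sqrt m\,u)\in\mathbb R^n$ satisfies $\mathbb E\,ww^\top=I_n$. By Lemma 1 and (R3) with $f=1$, the density of $(u_1,\dots,u_n)$ is $\det(w_1,\dots,w_n)^2/n!$. Integrating out the $\eta_i$ and applying (R3) again gives

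$$
\mathbb E_*e^{\mathrm i\langle\tau,Z\rangle}=\det M,\qquad M=\mathbb E\,\frac{ww^\top}{1-\mathrm i\langle\tau,u\rangle}.
$$

By rotation invariance, take $\tau=(t,0,\dots,0)$ with $t\ge0$. Reflection symmetry makes $M$ block diagonal. It consists of a $2\times2$ block $M_0$ and the block $a(t)I_{m-1}$, where

$$
a(t)=\mathbb E\,\frac{m\,(u^{(2)})^2}{1+t^2(u^{(1)})^2}.
$$

The function $a$ is positive and decreasing. The inequality $(1+v)^{-1}\le1-v+v^2$ and the moments of the sphere give

$$
a(t)\le1-\frac{t^2}{m+2}+\frac{3t^4}{(m+2)(m+4)}. \tag{7}
$$

*The mean.* As $t\to0$, we have $a(t)=1-t^2/(m+2)+O(t^4)$ and

$$
M_0=\begin{pmatrix}1-t^2/m&\mathrm it/\sqrt m\\ \mathrm it/\sqrt m&1-3t^2/(m+2)\end{pmatrix}+O(t^3).
$$

Hence $\det M=1-t^2+O(t^3)$, so $\mathbb E_*\|Z\|^2=2m$. Since $\mathbb ES^2=n(n+1)$, it follows that

$$
\mathbb E_*\|z\|^2=\frac{2(n-1)}{n(n+1)}\le\frac2n.
$$

*The lower tail.* Because $|1-\mathrm i\langle\tau,u\rangle|\ge1$ and $\mathbb E\,ww^\top=I_n$, the Cauchy–Schwarz inequality shows that $M_0$ has operator norm at most one. Thus $|\det M|\le a(\|\tau\|)^{m-1}$.

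Let $\zeta\sim N(0,I_m)$ be independent of $Z$, let $H=\min\{\|\zeta\|^2,m\}$, and fix $\beta\in[0,1]$. Monotonicity of $a$ and (7) give

$$
\mathbb E_*e^{-\beta\|Z\|^2/2}=\mathbb E\,e^{\mathrm i\sqrt\beta\langle\zeta,Z\rangle}\le\mathbb E\,a\bigl(\sqrt{\beta H}\bigr)^{m-1}\le e^{3\beta+3\beta^2m}\,\mathbb Ee^{-\beta H}.
$$

Moreover,

$$
\mathbb Ee^{-\beta H}\le e^{-\beta m}+(1+2\beta)^{-m/2}\le2e^{-\beta m+\beta^2m}.
$$

Together these yield $\mathbb E_*e^{-\beta\|Z\|^2/2}\le2e^4e^{-\beta n+4\beta^2n}$. Markov's inequality with $\beta=x/8$ now gives

$$
\mathbb P_*\bigl(\|Z\|^2\le2n(1-x)\bigr)\le2e^4e^{-nx^2/16}.
$$

This event occurs whenever $\|z\|^2\le2(1-x)/n$ and $S\le n$. The latter two events are independent, and $\mathbb P(S\le n)\ge1/2$. The stated bound follows. ∎

### A.5 Proof of Theorem 3

The assumption $L\le c_0\sqrt n$ and Bernoulli's inequality imply

$$
N^\kappa\ge1+\frac1{c_0\sqrt n}\ge(1+1/c_0)^{1/\sqrt n},\qquad\text{so}\qquad \log N\ge\frac{\sqrt n}3\log(1+1/c_0).
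$$

We may therefore fix an absolute $c_0\le1/100$ so small that

$$
N\ge b_n^2\qquad\text{and}\qquad 2N^ne^{-\sqrt N/2}\le N^{-2}. \tag{8}
$$

**Step 1: Centring.** Put $\bar y=\bar s^{\,\kappa}$, so that $y=\bar y\,(s/\bar s)^\kappa$. For $0<\kappa\le1$ and $v>0$, we have $1+\kappa\log v\le v^\kappa\le1+\kappa(v-1)$. Lemma 2 then gives

$$
\mathbb E_*y\ge y_0,\qquad y-y_0\le\kappa\bar y\Bigl[\Bigl(\frac s{\bar s}-1\Bigr)_++\frac1n\Bigr]. \tag{9}
$$

By Lemmas 1 and 3,

$$
\mathbb E_*\|X\|^2\le1-y_0(1-2/n)=r^2.
$$

Jensen's inequality shows that $Y=(r/\|X\|)^n$ satisfies $\mathbb E_*Y\ge1$. Consequently,

$$
\mathbb E_*|Y-1|\le2\,\mathbb E_*(Y-1)_+. \tag{10}
$$

**Step 2: Reduction to small caps.** Let $\rho$ now denote the radial function of $Q_0$. Polar integration gives

$$
\frac V{r^n}\mathbb E_*Y=\mathbb E\,\sigma\{\rho>0\}\le1,\qquad
\mathbb E\,\delta(Q_0/r)=\frac V{r^n}\mathbb E_*|Y-1|+\mathbb E\,\sigma\{\rho=0\}. \tag{11}
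$$

In particular, $V\le r^n$. Define

$$
y_+=(b_n/N)^\kappa,\qquad s_1=(b_n/N)^{1/2},\qquad h_1^2=1-s_1^\kappa=1-\sqrt{y_+}.
$$

Then $\bar y\le y_+<1$ and $h_1^2\ge(1-y_+)/2$. Let $\mathcal F$ be the event that $Q$ does not contain $h_1B$. This event controls three error terms.

- An outer facet with $s>s_1$ can exist only on $\mathcal F$. The quantity $Vr^{-n}\mathbb E_*[Y;\,s>s_1]$ is the expected $\sigma$-measure of the directions through such facets, so it is at most $\mathbb P(\mathcal F)$.
- Outside $\mathcal F$ we have $\rho>0$ everywhere, so $\mathbb E\,\sigma\{\rho=0\}\le\mathbb P(\mathcal F)$.
- Since $Q\subset Q_0$, with equality outside $\mathcal F$, we have $\delta(Q/r)\le\delta(Q_0/r)+\mathbf 1_{\mathcal F}$.

Combining these with (10) and (11) yields

$$
\mathbb E\,\delta(Q/r)\le2\,\mathbb E_*\bigl[(Y-1)_+;\,s\le s_1\bigr]+4\,\mathbb P(\mathcal F). \tag{12}
$$

On $\mathcal F$, some $n$ sample points span a hyperplane that cuts off an empty open cap of measure at least $\omega(s_1)$. By (5), $\omega(s_1)\ge s_1/(3\sqrt n)$. A union bound over the $n$-subsets and the two sides of the hyperplane, followed by (8), gives

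$$
\mathbb P(\mathcal F)\le2N^n\exp\Bigl(-\frac{(N-n)s_1}{3\sqrt n}\Bigr)\le2N^ne^{-\sqrt N/2}\le N^{-2}\le\frac L{\sqrt n}. \tag{13}
$$

The last inequality uses $L\ge N^{-\kappa}\ge1/N$ and $\sqrt n\le N$.

**Step 3: Fluctuations on small caps.** Set

$$
W=\Bigl(\frac s{\bar s}-1\Bigr)_++\Bigl(1-\frac{n\|z\|^2}2\Bigr)_++\frac1n.
$$

The first two terms are independent, so Lemmas 2 and 3 imply $\mathbb E_*e^{\sqrt nW}\le C$. By (9), $\|z\|\le1$ and $\kappa\le3/n$,

$$
r^2-\|X\|^2=(y-y_0)(1-\|z\|^2)+y_0\Bigl(\frac2n-\|z\|^2\Bigr)\le\frac{3y_+}nW.
$$

If $s\le s_1$, then $\|X\|^2\ge1-y\ge h_1^2\ge(1-y_+)/2$. Hence

$$
\log Y\le\frac n2\cdot\frac{r^2-\|X\|^2}{\|X\|^2}\le\frac{3y_+}{1-y_+}W.
$$

Apply (6) with $a=b_n^\kappa$ and $b=(N/b_n)^\kappa$, which is allowed by (8). Since $b_n^\kappa\le32$ for $n\ge3$,

$$
\frac{y_+}{1-y_+}=\frac1{(N/b_n)^\kappa-1}\le33L.
$$

Thus $\log Y\le\varepsilon\sqrt n\,W$ on $\{s\le s_1\}$, where $\varepsilon=100L/\sqrt n\le1$. Convexity gives $e^{\varepsilon v}-1\le\varepsilon e^v$ for $v\ge0$, and therefore

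$$
\mathbb E_*\bigl[(Y-1)_+;\,s\le s_1\bigr]\le\varepsilon\,\mathbb E_*e^{\sqrt nW}\le C\frac L{\sqrt n}.
$$

Substituting this and (13) into (12) proves the theorem. ∎

### A.6 Proofs of Theorems 4 and 5

For the lower bound in Theorem 4, there is nothing to prove if $\delta(P)>1/16$. Otherwise, combine (2), Theorem 2, and Theorem 1 with $t=\sqrt n$:

$$
\delta(P)\ge\frac c{\sqrt n}\sum_T\mu(T)\min\{\sqrt n,D_T\}\ge\frac c{32}\min\Bigl\{1,\frac L{\sqrt n}\Bigr\}.
$$

The upper bound has three cases.

- If $n=2$, the inscribed regular $N$-gon has $\delta\le7/N^2\le7L$, and $L\le1$.
- If $n\ge3$ and $L>c_0\sqrt n$, any simplex inside $B$ has $\delta\le1$, which suffices.
- If $n\ge3$ and $L\le c_0\sqrt n$, some realization of algorithm 1 meets the bound of Theorem 3.

This proves Theorem 4.

For Theorem 5, apply (4) to $B$, for which $\operatorname{as}(B)=n|B|$. Stirling's formula gives $n\,(n|B|)^\kappa\asymp1$, so

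$$
\lim_{N\to\infty}N^\kappa\delta_{n,N}=\tfrac12\operatorname{ldel}_{n-1}\,n\,(n|B|)^\kappa\asymp\operatorname{ldel}_{n-1}.
$$

Since $N^\kappa L\to1$, Theorem 4 shows that this limit has order $n^{-1/2}$. Dividing (4) for $K$ by (4) for $B_K$, and using the scale invariance of the relative error, gives the second assertion. ∎
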